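# Integrability beyond pure gravity: longest paths in bipolar planar graphs and increasing subsequences of Baxter permutations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the statistics of the longest directed path in planar graphs with a bipolar orientation, a discrete model of 2D gravity coupled to matter. Viewing these graphs as heaps of faces, we show that their generating function at height at most $n$ is the inverse of an explicit finite matrix. For weights depending on face degrees, we deduce that the height of a graph with $N$ edges, divided by $N^{3/4}$, converges to an explicit universal law. This gives the limit law of the longest increasing subsequence of a uniform Baxter permutation. For more general weights, which realize every Liouville parameter $0<\gamma<\sqrt2$, we obtain the exact exponent and limit law of the height in graphs with long boundaries.

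## 1. Introduction

Distances are among the few geometric observables of random planar graphs that can be enumerated exactly. The generating function for graphs with two legs at distance at most $n$ obeys an integrable recursion [2]. Di Francesco and Guitter [1] built its conserved quantities from an inversion relation between heaps of dimers and hard dimers, and this structure was later explained by continued fractions [3]. The conclusion of [1] suggests that such inversion relations should also govern decorated graphs, and points to other critical points of 2D gravity as an application. The natural test is a distance that remains solvable, with positive weights, once critical matter has changed the universality class.

Bipolar orientations supply such matter. Their encoding by walks in a quadrant [4] places them in the class of Liouville gravity with $\gamma=\sqrt{4/3}$, whereas pure gravity has $\gamma=\sqrt{8/3}$. They carry a directed distance between source and sink, the length $H$ of the longest directed path, which we call the *height*.

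Borga and Gwynne [5] proved that in the infinite bipolar triangulation the associated Busemann function converges to a $2/3$-stable process. They also obtained bounds up to constants, corresponding to $H\approx N^{3/4}$, for Boltzmann triangulations and for finite cells of the infinite one. Directed distances in maps with a spanning tree are treated in [6]. To our knowledge, neither an exact enumeration by height nor a limit law in finite volume was available. With uniform weights, this is Ulam's problem for Baxter permutations, whose analogue for all permutations was solved in [7,8].

We prove three results.

* For arbitrary face weights, graphs of height at most $n$ are counted by the inverse of a truncated matrix of "hard faces", Eq. (2.3).
* For a large class of degree weights, $H/N^{3/4}$ converges in law to an explicit multiple of a universal variable $L$, Eq. (5.1). In particular, the longest increasing subsequence of a uniform Baxter permutation of size $N$ satisfies
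$$\frac{{\rm LIS}}{N^{3/4}}\ \longrightarrow\ \sqrt{\frac{27}{32}}\;L .\tag{1.1}$$
The limit is positive and non-deterministic, and its fourth moment is $3/4$.
* For critical symmetric weights of parameter $\gamma\in(0,\sqrt2)$ and large boundary lengths $i,j$, the ratio $(i^p+j^p)/H^{p-1}$, with $p=4/\gamma^2$, converges to a Gamma variable of shape $2$, Eq. (6.3).

Section 2 derives the inversion relation (Sect. 2.2) and its restriction to bounded height (Sect. 2.3). Section 3 turns it into a problem of polynomial approximation, whose scaling limit is taken in Section 4. Section 5 passes to graphs of fixed size, and Section 6 treats general $\gamma$. Section 7 lists what remains open. Two analytic steps are placed in Appendices A and B. Throughout, $c$ and $C$ denote positive constants.

## 2. Generating functions for bipolar graphs: heaps of faces

### 2.1. Bipolar graphs and Baxter permutations

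A *bipolar graph* is a plane graph with an acyclic orientation having a single source and a single sink, both on the outer face. Multiple edges and bridges are allowed. We use the following classical properties [9]:

* (B1) The outer contour consists of two directed paths from source to sink, the left and right *boundaries*.
* (B2) Each inner face is bounded by two directed paths sharing only their ends, its left and right *sides*. If their lengths are $a$ and $b$, the face has *type* $(a,b)$.
* (B3) There is no cyclic sequence of inner faces in which each shares an edge with the next and lies on its left.

We assign a weight $t$ to each edge and $g_{a,b}\ge0$ to each inner face of type $(a,b)$. Let $Z_{ij}$ be the generating function of bipolar graphs with boundary lengths $i$ and $j$, with $Z_{00}=1$ for the single vertex. We write $Z^{\le n}_{ij}$ and $Z^{>n}_{ij}$ for the contributions of heights $H\le n$ and $H>n$.

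A Baxter permutation is a permutation $\pi$ with no indices $a<b<b+1<d$ such that $\pi_{b+1}<\pi_a<\pi_d<\pi_b$ or $\pi_b<\pi_d<\pi_a<\pi_{b+1}$. By [10], those of size $N$ are in bijection with bipolar graphs with $N$ edges. Points correspond to edges, and two points are in increasing position exactly when their edges lie on a common directed path. Hence ${\rm LIS}=H$.

Adding an edge from source to sink on each side preserves $H$. A uniform Baxter permutation of size $N$ thus corresponds to $g_{a,b}=1$, $i=j=1$ and $N+2$ edges.

### 2.2. Inversion relation

A bipolar graph is a heap of faces piled from left to right. The counterpart of a hard dimer configuration is a *row*, namely a chain of single edges and single faces placed end to end. Give weight $1/t$ to each single edge of a row and $-g_{a,b}$ to each face. The generating function $D_{ij}$ of rows with boundary lengths $i,j$ is then
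$$\sum_{i,j\ge0}D_{ij}x^iy^j=\frac1{K(x,y)},\qquad K(x,y)=1-\frac{xy}t+\sum_{a,b\ge1}g_{a,b}\,x^ay^b .\tag{2.1}$$
We have the inversion relation
$$\sum_k Z_{ik}D_{kj}=\delta_{ij}.\tag{2.2}$$

The proof is the usual cancellation for heaps [11,1]. Call an inner face *exposed* if its whole right side lies on the right boundary. Gluing a row to the right boundary of a bipolar graph gives a bipolar graph with a marked set of exposed faces. Conversely, any set of exposed faces can be removed by deleting their right sides, which are edge-disjoint and have bivalent inner vertices.

The product of the weights of the graph and of the row equals $t^{-j}$ times the weight of the glued graph, with a sign $-1$ per marked face. By (B3), a graph with an inner face has an exposed face, so its signs sum to zero. Only the path of length $i=j$ survives, and it contributes $1$.

### 2.3. Cutting along a longest path

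Let $D_{[n]}=(D_{ij})_{0\le i,j\le n}$. Our first result is that truncating $D$ bounds the height:
$$\boxed{\,Z^{\le n}_{ij}=\big(D_{[n]}^{-1}\big)_{ij}\qquad(0\le i,j\le n)\,}\tag{2.3}$$

To prove it, note that two directed paths from source to sink meet their common vertices in the same order. They therefore have a left and a right envelope, and these have the same total length as the two paths. The envelopes of two longest paths are thus longest paths, so there is a leftmost longest path.

Cut a graph of height $m$ along this path. The left piece is a bipolar graph whose right boundary is its *unique* longest path. The right piece is a bipolar graph whose left boundary is *a* longest path.

Conversely, glue two such pieces along a seam of length $m$. The result is acyclic, since every excursion away from the seam rejoins it further on, and so it is bipolar. For any path from source to sink, its two envelopes with the seam lie one in each piece. The path therefore has length at most $m$, and equality forces its left envelope to be the seam. Hence the seam is the leftmost longest path.

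The graphs of height $m$ thus contribute a product $A_{im}A'_{mj}$ to $Z_{ij}$, where the edges of the seam are weighted in $A'$ only. Since boundaries are directed paths, $A$ is upper triangular and $A'$ is lower triangular.

As formal series in the $g_{a,b}$, these matrices have banded coefficients and invertible diagonal constant terms, so they may be multiplied and inverted freely. From $Z=AA'$ and (2.2) we get $D=A'^{-1}A^{-1}$. This is a lower triangular matrix times an upper triangular one, so $D_{[n]}=A'^{-1}_{[n]}A^{-1}_{[n]}$. Inverting gives (2.3).

For illustration, Baxter permutations give
$$Z_{11}^{\le2}=\frac{t(1-2t)}{1-3t+2t^2-t^3}=t+t^2+t^2\,(t+2t^2+5t^3+12t^4+28t^5+\cdots),$$
in agreement with the count of those avoiding $123$ [12]. For triangulations ($g_{1,2}=g_{2,1}=1$),
$$Z_{11}^{\le4}=t\,\frac{1-5t^3-t^6-2t^9}{1-6t^3-14t^9}=t+t^4+5t^7+42t^{10}+\cdots$$

## 3. Exact solution for degree weights

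### 3.1. The spectral measure

In Sections 3 to 5 the weights depend only on the degree, $g_{a,b}=g_{a+b}$. Set
$$V'(x)=\sum_{k\ge2}g_kx^{k-1},\qquad f(x)=\frac1x+\frac xt-V'(x).$$
The kernel is then a divided difference:
$$K(x,y)=-xy\,\frac{f(x)-f(y)}{x-y}.\tag{3.1}$$
This symmetry also underlies the enumeration without heights in [13]. We assume:

* (H1) Some odd $k$ has $g_k>0$, and $x^3V'''(x)=2$ has a root $x_c>0$ strictly inside the disk of convergence of $V'$.

Such a root always exists when finitely many weights are nonzero. Define
$$\frac1{t_c}=\frac1{x_c^2}+V''(x_c),\qquad \delta=\frac1t-\frac1{t_c},\qquad c_3=\frac1{x_c^4}+\frac{V''''(x_c)}6,$$
so that
$$f(x_c+\xi)=f(x_c)+\delta\,\xi-c_3\,\xi^3+O(\xi^4).\tag{3.2}$$

Let $0<t\le t_c$. For $x=se^{\mathrm i\varphi}$, put
$$G(s,\varphi)=\frac{K(x,\bar x)}{s^2}=\frac1{s^2}-\frac1t+\sum_{a,b} g_{a,b}\,s^{a+b-2}\cos\big((a-b)\varphi\big).\tag{3.3}$$
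For $s<x_c$ we have $\partial_sG(s,\varphi)\le\partial_sG(s,0)<0$. Also $G(x_c,\varphi)\le G(x_c,0)=-\delta$, with strict inequality for $\varphi\ne0$. Hence
$$\Omega=\{|x|<x_c:\ K(x,\bar x)>0\}$$
is a star-shaped Jordan domain. Its boundary is analytic, except at the point $x_c$ when $t=t_c$. Let $x_-<0<x_+$ be its real boundary points.

By (3.1), ${\rm Im}f(x)=-G\,{\rm Im}\,x$. So $f$ is real on $\partial\Omega$. As it has one simple pole in $\Omega$, the argument principle shows that it maps the upper half of $\Omega$ conformally onto the lower half-plane. The upper arc of $\partial\Omega$ is mapped bijectively onto $[\lambda_-,\lambda_+]$, where $\lambda_\pm=f(x_\pm)$.

Let $x(\lambda)$ be the inverse of $f$ on this arc, and $m(z)\sim1/z$ its inverse on $\Omega$. Define
$$d\rho(\lambda)=\frac{{\rm Im}\,x(\lambda)}\pi\,d\lambda,\qquad h_j(\lambda)=\frac{{\rm Im}\,\big(x(\lambda)^{j+1}\big)}{{\rm Im}\,x(\lambda)} .$$
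Cauchy's formula gives
$$m(z)^{j+1}=\int\frac{h_j(\lambda)\,d\rho(\lambda)}{z-\lambda}.\tag{3.4}$$
In particular, $\rho$ is a probability measure.

### 3.2. Heights and polynomial approximation

Let $\Pi_n$ be the orthogonal projection of $L^2(\rho)$ onto polynomials of degree at most $n$. We claim that $Z^{\le n}_{ij}=\int h_i\,\Pi_nh_j\,d\rho$ for $t\le t_c$. Letting $n\to\infty$ gives $Z_{ij}=\int h_ih_j\,d\rho$, and by subtraction
$$\boxed{\,Z^{>n}_{11}=\min_{\deg P\le n}\int\big(2\,{\rm Re}\,x(\lambda)-P(\lambda)\big)^2\,d\rho(\lambda)\,}\tag{3.5}$$

To prove the claim, define monic polynomials $\Phi_i$ of degree $i$ by
$$\sum_i\Phi_i(\lambda)x^i=\frac1{x\,(f(x)-\lambda)} .$$
Eq. (3.4) at $z=f(x)$ gives $\int\Phi_ih_j\,d\rho=\delta_{ij}$. With $j=0$ and partial fractions, it also gives
$$\int\frac{d\rho(\lambda)}{xy\,(f(x)-\lambda)(f(y)-\lambda)}=-\frac{x-y}{xy\,(f(x)-f(y))}=\frac1{K(x,y)}.$$
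Thus $D_{ij}=\int\Phi_i\Phi_j\,d\rho$. Similar manipulations of kernels are used in [14].

It follows that $D_{[n]}$ is positive definite and that its inverse has entries $\int h_i\Pi_nh_j\,d\rho$. In particular, the rational function (2.3) has no pole for $0<t\le t_c$. By Pringsheim's theorem its series converges there, which proves the claim.

This is the integrable structure found in [1,3] for undecorated graphs. The moments of $\rho$ count nonnegative walks with a weight $R_n$ per descent from height $n$ and $S_n$ per level step, where $R_n,S_n$ are the recurrence coefficients of its orthogonal polynomials. Here $\det D_{[n]}$ is the Hankel determinant of $\rho$, and (2.3) gives $Z^{\le n}_{nn}=1/(R_1\cdots R_n)$.

## 4. Scaling limit

### 4.1. Definition of the scaling function

For a function $B$ and a weight $M$ on $\mathbb R$, let
$$E_r(B,M)=\inf_U\int_{\mathbb R}|B(k)-U(k)|^2M(k)\,dk,$$
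where $U$ runs over tempered functions whose Fourier transform is supported in $[-r,r]$. With $\vartheta(k)=\frac23\,{\rm arcsinh}\,k$, the scaling function is
$$F(r)=E_r(B,M),\qquad B(k)=k\cosh\vartheta(k),\qquad M(k)=\frac{\sinh\vartheta(k)}k .\tag{4.1}$$
Let $W=\lambda_+-\lambda_-$, and set $\sigma=\frac14(27c_3W^2t_c^3)^{1/4}$, with $W$ taken at $t_c$. If $t=t_ce^{-u}$, $u\downarrow0$ and $nu^{3/4}/\sigma\to r>0$, then
$$\boxed{\,Z^{>n}_{11}\sim\frac{16\sqrt3}{27\pi c_3^2t_c^3}\;u^3F(r)\,}\tag{4.2}$$

### 4.2. Proof of the convergence

Parametrize $\partial\Omega$ by $\alpha\in[-\pi,\pi]$ through $f(x)=\lambda_+-W\sin^2(\alpha/2)$, with ${\rm Im}\,x$ of the sign of $\alpha$.

On the non-real part of $\partial\Omega$ we have $f'\neq0$, and $f''(x_-)\neq0$, both because $\partial_sG<0$. Away from $\alpha=0$, the periodic function $x(\alpha)$ is therefore analytic jointly in $(\alpha,t)$ up to $t=t_c$, and ${\rm Im}\,x/\sin\alpha>0$.

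Near $\alpha=0$ we use the normal form of two coalescing critical points [15]. By (3.2), there is a real-analytic change of variable $x=x_c+\xi(\zeta,\delta)$, with $\xi=\zeta+O(\zeta^2)+O(\delta)$, in which exactly
$$f={\rm const}+c_3(3\eta^2\zeta-\zeta^3),\qquad \eta^2\sim\frac{\delta}{3c_3}.$$
The point $x_+$ is $\zeta=-\eta$. Put $\epsilon=4(c_3\eta^3/W)^{1/2}$, so that $\epsilon\sim u^{3/4}/\sigma$. Solving the cubic gives
$$\zeta=\eta\big(-\cosh\vartheta(\kappa)+\mathrm i\sqrt3\sinh\vartheta(\kappa)\big),\qquad\kappa=\frac{2\sin(\alpha/2)}\epsilon .$$
Since $\eta\asymp\epsilon^{2/3}$, we obtain, uniformly in $|\alpha|\le\pi$ and for $0\le l\le3$,
$$\frac{{\rm Im}\,x}{\sin\alpha}\asymp(\epsilon+|\alpha|)^{-1/3},\qquad|\partial_\alpha^l(x-x_c)|\le C(\epsilon+|\alpha|)^{2/3-l}.$$

Now set $\alpha=\epsilon k$ and
$$B_\epsilon(k)=\frac{(x_c-{\rm Re}\,x)\sin\alpha}{\eta\epsilon},\qquad M_\epsilon(k)=\frac{\epsilon\,{\rm Im}\,x}{\sqrt3\,\eta\sin\alpha}.$$
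These functions converge pointwise to $B$ and $M$. On $|k|\le\pi/\epsilon$ they satisfy
$$M_\epsilon\asymp(1+|k|)^{-1/3},\qquad|B_\epsilon|\le C(1+|k|)^{5/3},\qquad|B_\epsilon'''|\le C(1+|k|)^{-4/3}.$$

As $P$ runs over polynomials of degree at most $n$, the product $P(\lambda)\sin\alpha$ runs over odd trigonometric polynomials of degree at most $n+1$. Oddness need not be imposed, since $B_\epsilon$ is odd and $M_\epsilon$ is even. So (3.5) becomes
$$Z^{>n}_{11}=\frac{16\sqrt3\,c_3\eta^6}\pi\,\min_U\int_{-\pi/\epsilon}^{\pi/\epsilon}|B_\epsilon-U|^2M_\epsilon\,dk,$$
where $U$ is $2\pi/\epsilon$-periodic with frequencies at most $(n+1)\epsilon\to r$. By Appendix A the minimum tends to $F(r)$, which proves (4.2).

### 4.3. Behavior of the scaling function

The function $F$ is positive and non-increasing, and
$$F(r)\sim\frac{16}{81\,r^4}\quad(r\to0),\qquad F(r)=e^{-2r+o(r)}\quad(r\to\infty).\tag{4.3}$$
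The first estimate is derived in Appendix B. For the second, we use the Bessel integral
$$\int_0^\infty\sin(\omega k)\,\frac{\sinh\vartheta(k)}{\sqrt{1+k^2}}\,dk=\frac{\sqrt3}2K_{2/3}(\omega).$$
It shows that for $\omega>0$ the Fourier transform $\widehat B$ is a nonzero multiple of $(K_{2/3}(\omega)/\omega)'$. This function has constant sign and size $e^{-\omega+o(\omega)}$.

For the upper bound, obtain $U$ by cutting $\widehat B$ off smoothly between $r-1$ and $r$, and use Plancherel's identity and the boundedness of $M$. For the lower bound, pair $B-U$ with a function whose Fourier transform is a fixed smooth nonnegative bump translated to $(r,r+1)$. The term $U$ drops out, and the Cauchy–Schwarz inequality gives both the bound and $F>0$.

## 5. Graphs of fixed size

### 5.1. The limit law

Let $\mathbb P_N$ be the law on bipolar graphs with $i=j=1$ and $N$ edges proportional to the product of the face weights. In addition to (H1), assume:

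* (H2) The degrees $k$ with $g_k>0$ have greatest common divisor $1$, or else only $g_3$ is nonzero, in which case we take $N\equiv1\bmod3$.

Then there is a variable $L\in(0,\infty)$, whose law does not depend on the weights, such that in distribution
$$\boxed{\,\frac H{\sigma N^{3/4}}\longrightarrow L,\qquad\int_0^\infty e^{-v}\,\mathbb P\big(Lv^{3/4}>r\big)\,\frac{dv}{v^4}=\frac{16}9F(r)\,}\tag{5.1}$$
Integrating against $r^{s-1}$ gives the Mellin transform, which characterizes the law:
$$\mathbb E[L^s]=\frac{16\,s}{9\,\Gamma(3s/4-3)}\int_0^\infty r^{s-1}F(r)\,dr\qquad({\rm Re}\,s>4).\tag{5.2}$$

Eq. (4.2) only controls averages over $N$. We remove the averaging by comparing nearby sizes.

### 5.2. From bipolar graphs to walks in a quadrant

The bijection of [4] builds a bipolar graph edge by edge. A graph with $N$ edges and boundary lengths $i,j$ is encoded by a walk of $N-1$ steps in $\mathbb Z_{\ge0}^2$ from $(0,i-1)$ to $(j-1,0)$. Each face of type $(a,b)$ gives a step $(1-a,b-1)$, and all other steps are $(1,-1)$.

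In this construction, the edges of a directed path are added in their order along the path. Moreover, whether two edges lie on a common directed path depends only on the steps made between them (see also [16]). For a time interval $I$, let $Y(I)$ be the largest number of edges added during $I$ that lie on one directed path. It is a function of the steps in $I$. It is monotone and subadditive in $I$, and it equals $H$ on the full interval.

Give the steps the probabilities $t_c/x_c^2$ and $t_c\,g_{a+b}\,x_c^{a+b-2}$. By the definition of $x_c$ and $t_c$, these sum to one and have mean zero. The correlation of the two coordinates is $-1/2$, and there are exponential moments. Under $\mathbb P_N$ we see this walk conditioned to stay in the quadrant and return to the origin. Reversing time amounts to exchanging the coordinates.

Let $q_m(y)$ be the probability of going from $0$ to $y$ in $m$ steps inside the quadrant. When the gcd is $1$, the differences of steps generate $\mathbb Z^2$. Theorems 1 and 5 of [17] then give, uniformly in $y$,
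$$\sum_yq_m(y)=O(m^{-3/2}),\qquad m^{5/2}q_m(y)=\phi(y/\sqrt m)+o(1),\tag{5.3}$$
where $\phi(y)=Cy_1y_2(y_1+y_2)e^{-c(y_1^2+y_1y_2+y_2^2)}$. For triangulations the walks are standard Young tableaux with three rows. The hook formula and Stirling's formula then give (5.3) on the coset $y_2-y_1\equiv m\bmod3$.

Splitting the walk at intermediate times, we draw three consequences from (5.3).

* (W1) The contribution of size $N$ to $Z_{11}(t_c)$ is asymptotic to $CN^{-4}$.
* (W2) Let $m$, $N-m$ and $N'-m$ tend to infinity while staying comparable. The laws of the first $m$ steps under $\mathbb P_N$ and $\mathbb P_{N'}$ are arbitrarily close in total variation, provided that $(1-m/N)/(1-m/N')$ is close enough to $1$. The same holds for the last $m$ steps.
* (W3) Under $\mathbb P_N$, the steps in $[\varepsilon N,(1-\varepsilon)N]$ have density at most $C_\varepsilon$ with respect to independent steps.

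For (W2), the two laws coincide given the position $y$ at time $m$. Up to $o(1)$ in total variation, this position has law proportional to
$$y_1^2y_2^2(y_1+y_2)^2\exp\Big(-c\,\frac{y_1^2+y_1y_2+y_2^2}{m(1-m/N)}\Big).$$
For (W3), the density is at most $\sum_yq_{\varepsilon N}(y)\,\sup_yq_{\varepsilon N}(y)/q_{N-1}(0)$.

### 5.3. Proof of the limit law

Write $X_N=H/(\sigma N^{3/4})$. Eq. (4.2) at $u=1/T$, together with (W1), gives
$$\limsup_{T\to\infty}\frac1T\sum_{T\le N\le2T}\mathbb P_N\big(H>\sigma rT^{3/4}\big)\le CF(r).\tag{5.4}$$

*The ends of the walk are negligible.* Let $I$ consist of the first, or the last, $\varepsilon N$ steps. For every $\beta>0$,
$$\lim_{\varepsilon\to0}\ \limsup_{N\to\infty}\ \mathbb P_N\big(Y(I)>\beta N^{3/4}\big)=0.\tag{5.5}$$
Indeed, by (W2) we may replace $\mathbb P_N$ by $\mathbb P_{N'}$ for any $N'\in[\sqrt\varepsilon N,2\sqrt\varepsilon N]$, with an error that vanishes with $\varepsilon$. We then bound $Y(I)$ by $H$ and average over $N'$. By (5.4), the result is at most $CF(\beta\varepsilon^{-3/8}/\sigma)$, which tends to $0$.

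*Nearby sizes have nearby laws.* Suppose $N'/N\to1$. By (W2), the first $(1-\varepsilon)N$ steps can be coupled to agree with probability tending to one. By (5.5) and subadditivity, the Lévy distance between the laws of $X_N$ and $X_{N'}$ tends to $0$. Combined with (5.4), this also shows that $X_N$ is tight.

*Convergence.* By the last step and the Arzelà–Ascoli theorem, any sequence $T\to\infty$ has a subsequence with the following property. The law of $X_N$ tends to a law $\pi_v$ whenever $N/T\to v>0$, and $\pi_v$ is continuous in $v$.

Fix $r$, and let $\nu_T$ put at $N/T$ a mass equal to $T^3$ times the weight at $t_c$ of the graphs of size $N$ with $H>\sigma rT^{3/4}$. By (4.2), the Laplace transform of $\nu_T$ tends to a constant times $\mu^3F(r\mu^{3/4})$ for every $\mu>0$. Hence $\nu_T$ converges to the measure with this transform. That measure has no atom at $0$, because the transform vanishes as $\mu\to\infty$ by (4.3). Using (W1), we get for all but countably many $r$
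$$\int_0^\infty e^{-\mu v}\,\pi_v\big(Xv^{3/4}>r\big)\frac{dv}{v^4}=C_*\,\mu^3F(r\mu^{3/4}),\qquad\mu>0,\tag{5.6}$$
with a constant $C_*$ independent of the subsequence.

This determines the continuous family $\pi_v$. So $X_N$ converges in law to some $L\ge0$, and all the $\pi_v$ equal its law. By monotonicity, (5.6) extends to all $r$.

*The limit is positive.* Since $F>0$, we have $\mathbb P(L>0)>0$. By (5.5) and (W3), there is $\beta>0$ such that $m$ independent steps give $Y>\beta m^{3/4}$ with probability at least $\beta$, for all large $m$. Split the middle third of the walk into $l$ blocks. By (W3),
$$\limsup_N\ \mathbb P_N\big(H\le\beta\lfloor N/3l\rfloor^{3/4}\big)\le C(1-\beta)^l .$$
Letting $l\to\infty$ gives $\mathbb P(L=0)=0$.

*Universality.* Two probability laws on $(0,\infty)$ satisfying (5.6) have proportional Mellin transforms, so they are equal. Thus $C_*$ does not depend on the weights. We evaluate it next, which completes the proof of (5.1).

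### 5.4. Application to Baxter permutations and triangulations

For Baxter permutations, $V'(x)=x/(1-x)$, and
$$x_c=\tfrac12,\quad t_c=\tfrac18,\quad c_3=32,\quad x_-=\tfrac{1-\sqrt3}2,\quad W=6\sqrt3,\quad\sigma=\sqrt{27/32}.$$
The Baxter numbers are asymptotic to $32\cdot8^N/(\pi\sqrt3N^4)$ [18]. Taking the two added edges into account, the constant in (W1) is $1/(2\pi\sqrt3)$. The prefactor in (4.2) is $8\sqrt3/(27\pi)$. Their ratio is $C_*=16/9$, and (1.1) follows.

For triangulations,
$$x_c=1,\quad t_c=\tfrac13,\quad c_3=1,\quad W=\tfrac{27}4,\quad\sigma=\tfrac{3\sqrt3}8 .$$
The number of graphs with $3m+1$ edges is asymptotic to $\sqrt3\,27^m/(\pi m^4)$. This gives $C_*=16/9$ again, an independent check of the constants.

The variable $L$ satisfies
$$\mathbb E[L^4]=\frac{256}{243},\qquad\log\mathbb P(L>x)\sim-\frac{27}{16}x^4\quad(x\to\infty).\tag{5.7}$$
To see this, write the integral in (5.1) as $\mathbb E\,J\big((r/L)^{4/3}\big)$, where $J(z)=\int_z^\infty e^{-v}v^{-4}dv$. Since $z^3J(z)$ increases to $1/3$ as $z\downarrow0$, the first formula follows from (4.3).

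For the second, all moments of $L$ are finite by (5.2), and $c_\varepsilon e^{-(1+\varepsilon)z}\le J(z)\le z^{-3}e^{-z}$. Hölder's inequality and (4.3) give $\log\mathbb E\exp(-sL^{-4/3})\sim-2s^{3/4}$. De Bruijn's Tauberian theorem [19, Theorem 4.12.9] converts this into the stated tail.

## 6. Other universality classes

### 6.1. Graphs with long boundaries

We return to weights $g_{a,b}=g_{b,a}\ge0$. We assume that $\sum g_{a,b}s^{a+b}<\infty$ for some $s>1$, that the differences $a-b$ with $g_{a,b}>0$ have gcd $1$, and that
$$\sum(b-1)g_{a,b}=1,\qquad\frac1t=1+\sum g_{a,b}.\tag{6.1}$$
These equations say that the steps of Sect. 5.2, taken with probabilities $t$ and $tg_{a,b}$, form a centered walk. Its correlation is $-\cos\theta$, where
$$\cos\theta=\frac{1+\sum(a-1)(b-1)g_{a,b}}{1+\sum(a-1)^2g_{a,b}} .\tag{6.2}$$
In the correspondence used in [4], $\theta=\pi\gamma^2/4$. Mixing the types $(2,2)$, $(1,2)$, $(1,k)$ and their mirror images produces every $\theta\in(0,\pi/2)$, hence every $\gamma\in(0,\sqrt2)$. Put
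$$p=\frac\pi\theta=\frac4{\gamma^2},\qquad\beta=1-\frac1p .$$

The quantity $Z_{ij}/t$ is a Green function of the walk killed outside the quadrant, so it is finite. Sample a graph with boundary lengths $i,j$ proportionally to its weight. We claim that there is $C_0>0$ such that, as $i,j\to\infty$ with $i\asymp j$,
$$\boxed{\,C_0\,\frac{i^p+j^p}{H^{p-1}}\ \longrightarrow\ \Gamma_2\,}\tag{6.3}$$
in distribution, where $\Gamma_2$ has density $ze^{-z}$ on $(0,\infty)$.

Thus $H$ is of order $i^{1/\beta}$. On the diffusive scale $N\approx i^2$, this corresponds to a directed dimension $2-\gamma^2/2$.

### 6.2. The kernel on a half-plane

Eq. (3.1) is no longer available, but the analysis of (3.3) applies with $x_c=1$. The closure of $\Omega$ meets the unit circle only at $1$, where
$$K(1-\xi,1-\xi')=C(\xi^2+2\xi\xi'\cos\theta+\xi'^2)+O\big((|\xi|+|\xi'|)^3\big).$$
At this point two analytic arcs of $\partial\Omega$ meet with interior angle $\pi\beta$.

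On $\overline\Omega\times\overline\Omega$, the kernel vanishes only for $x\in\partial\Omega$ and $y=\bar x$, and this zero is simple unless $x=1$. Indeed, two roots $y_1,y_2$, or a double root, would give
$$\frac1{xy_1y_2}=\sum g_{a,b}\,x^{a-1}\,\frac{y_1^{b-1}-y_2^{b-1}}{y_1-y_2}.$$
By (6.1) the right side has modulus at most $1$, which forces $x=y_1=y_2=1$. This settles the case $x\in\partial\Omega$. By symmetry, for $x\in\Omega$ no root lies on $\partial\Omega$. The number of roots in $\Omega$ is then constant, and it is zero at $x=0$.

Let $x(w)$ map ${\rm Re}\,w>0$ conformally onto $\Omega$, with $x(1)=0$ and $x(0)=1$. At the corner, $1-x(w)\sim c_1w^\beta$ with $c_1>0$ [20, Theorem 3.9]. By Schwarz reflection, this holds in a sector wider than the half-plane. Define
$$u_j(w)=\frac{w^{\beta-1/2}}{(1+w)^{\beta+1/2}}\,x(w)^j,\qquad T(w,w')=\frac{u_0(w)u_0(w')}{K(x(w),x(w'))}.$$
Under dilation, $\varepsilon T(\varepsilon w,\varepsilon w')$ tends to
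$$T_0(w,w')=\frac{C\,(ww')^{\beta-1/2}}{w^{2\beta}+2(ww')^\beta\cos\theta+w'^{2\beta}} .$$

For $w$ on the imaginary axis, separate the pole at $w'=-w$:
$$T=\frac{s(w)}{w+w'}+R(w,w'),\qquad T_0=\frac{s_0}{w+w'}+R_0(w,w').\tag{6.4}$$
Our description of the zeros of $K$ shows that $s$ is continuous and positive away from $0$, including at infinity. It also shows that $R=O\big(1/((1+|w|)(1+|w'|))\big)$ away from the origin.

At the origin, $s(w)\to s_0>0$ and $R-R_0=o\big(1/(|w|+|w'|)\big)$, while $|R_0|\le C/(|w|+|w'|)$ everywhere. After dilation, these statements are immediate away from $w+w'=0$. Near that line, $\varepsilon^{-2\beta}K(x(\varepsilon w),x(\varepsilon w'))/(w+w')$ is holomorphic and converges uniformly to a nonvanishing function, so Cauchy's estimates apply.

Let $\mathcal H$ be the Hardy space of Laplace transforms of $L^2(0,\infty)$. By (6.4) and Hilbert's inequality, there is a bounded operator $T$ on $\mathcal H$ sending $1/(\cdot+w')$ to $T(\cdot,w')$. It is the compression to $\mathcal H$ of multiplication by $s$ plus the integral operator with kernel $R(w,\bar w')$. The operator $T_0$ is defined in the same way.

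Let $\Pi_n$ now project on the first $n+1$ vectors of the orthonormal basis $\sqrt2(1-w)^l/(1+w)^{l+1}$, $l\ge0$. Since $u_j$ vanishes to order exactly $j$ at $w=1$, the $u_j$ are triangular in this basis. As $T(w,w')=\sum D_{ij}u_i(w)u_j(w')$ near $(1,1)$, Eq. (2.3) becomes
$$Z^{\le n}_{ij}=\big\langle\Pi_nu_i,(\Pi_nT\Pi_n)^{-1}\Pi_nu_j\big\rangle.\tag{6.5}$$
Here (2.3) holds numerically because $Z_{ij}<\infty$. It still holds when all $g_{a,b}$ are multiplied by a factor in $[0,1]$. The symmetric matrix $D_{[n]}$ therefore stays invertible along this deformation and is positive definite. Hence $T\ge0$.

### 6.3. Solution of the scale-invariant problem

For $b\in L^2(0,\infty)$ and $z$ imaginary, set $\tilde b(z)=\int_0^\infty\omega^{-1/2-\beta z}b(\omega)\,d\omega$. Integrating the Laplace transform of $b$ against $w^{\beta z-1/2}$ gives $\Gamma(\frac12+\beta z)\,\tilde b(z)$.

The operator $T_0$ commutes with dilations, so it multiplies $\tilde b$ by a function. We compute this function on the vector $1/(w+1)$, using
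$$\int_0^\infty\frac{v^z\,dv}{v^2+2v\cos\theta+1}=\frac{\pi\sin\theta z}{\sin\theta\,\sin\pi z}.$$
It equals $C|\tau(z)|^2$, where
$$\tau(z)=\frac{A^z\,\Gamma(1+z)}{\Gamma(1+z/p)\,\Gamma(\frac12+\beta z)},\qquad A=\beta^\beta p^{-1/p}.$$
By Stirling's formula, $\tau$ and $1/\tau$ are bounded and analytic in ${\rm Re}\,z\ge0$. Thus $T_0=C\Lambda\Lambda^*\ge c_0>0$, where the multiplier $\Lambda$ of symbol $\tau$ and its inverse both preserve $L^2(r,\infty)$ for every $r$.

Let $b_y$ have Laplace transform $w^{\beta-1/2}e^{-yw^\beta}$. Then $\tilde b_y/\tau=\Gamma(1+z/p)(Ay)^{-z}/(\beta y)$, that is,
$$\Lambda^{-1}b_y(\omega)=\frac{p}{y\sqrt\omega}\,U_ye^{-U_y},\qquad U_y=(Ay)^p\omega^{1-p}.$$
If $P_r$ projects on $L^2(0,r)$, the triangularity of $\Lambda$ gives, for $0<r\le\infty$,
$$\big\langle P_rb_y,(P_rT_0P_r)^{-1}P_rb_{y'}\big\rangle=\frac C{yy'}\int_0^rU_yU_{y'}\,e^{-U_y-U_{y'}}\,\frac{d\omega}\omega.\tag{6.6}$$

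### 6.4. Proof of the Gamma law

We first show that $T$ is invertible. Let $\psi(w)=1/(1+lw)$ with $l$ large. The kernel
$$R(w,\bar w')-\overline{\psi(w)}\,R_0(w,\bar w')\,\psi(w')$$
is $o\big(1/(|w|+|w'|)\big)$ at the origin and square integrable away from it. It therefore defines a compact operator. Up to a compact form,
$$\langle v,Tv\rangle=\langle\psi v,T_0\psi v\rangle+\int(s-s_0|\psi|^2)|v|^2\ \ge\ \int\big(s-(s_0-c_0)|\psi|^2\big)|v|^2,$$
with integrals over the imaginary axis. For large $l$, the last weight is bounded below by a positive constant. Since $T\ge0$, it remains to exclude a kernel.

Suppose $Tv=0$. By (6.5) and the Cauchy–Schwarz inequality,
$$|\langle u_j,\Pi_nv\rangle|^2\le Z_{jj}\,\langle\Pi_nv,T\Pi_nv\rangle\longrightarrow0 .$$
So $v$ is orthogonal to every $u_j$. These span a dense subspace, because $u_0$ is outer and polynomials are dense among functions holomorphic in $\Omega$ and continuous on $\overline\Omega$. Hence $v=0$, and $T\ge c>0$. In particular $Z_{ij}=\langle u_i,T^{-1}u_j\rangle$.

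Now let $c_1in^{-\beta}\to y$ and $c_1jn^{-\beta}\to y'$, and conjugate by the unitary dilation $v(w)\mapsto n^{-1/2}v(w/n)$. The three ingredients of (6.5) converge.

* The operator $T$ tends strongly to $T_0$, by (6.4) and dominated convergence.
* The projection $\Pi_n$ tends strongly to $P_2$, because $\big(\frac{1-w/n}{1+w/n}\big)^{n+1}\to e^{-2w}$.
* The vector $n^\beta u_i$ tends to $b_y$ in norm. Domination follows from $|x(w)|\le e^{-c\min(|w|,1)^\beta}$ on the axis.

Since $T\ge c$, the inverses of the compressions also converge strongly. Thus $Z^{\le n}_{ij}/Z_{ij}$ tends to the ratio of (6.6) at $r=2$ and $r=\infty$. This ratio is
$$\mathbb P\big(\Gamma_2\ge2^{1-p}A^p(y^p+y'^p)\big),$$
which proves (6.3) with $C_0=2^{1-p}(Ac_1)^p$.

For illustration, triangulations have $p=3$ and $c_1^3=27/4$, so that $(i^3+j^3)/(4H^2)\to\Gamma_2$.

## 7. Conclusion

Two elementary facts drive the solution: heaps of faces are inverse to rows of hard faces, and a leftmost longest path cuts a graph into two independent pieces. The first adapts the inversion of [11,1]. The second adapts the cutting along leftmost geodesics of [3], used for directed paths in [5]. Together they identify the height with the index in a triangular factorization of an explicit matrix.

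Several questions remain. For $\gamma\ne\sqrt{4/3}$ we have treated free size and symmetric weights only, although (2.3) holds for all weights. Cutting along a leftmost *shortest* directed path gives the opposite triangular factorization of $Z$, whose asymptotics we have not studied. Finally, the method relies on the orientation, and it does not determine the undirected graph distance in these models.

## Appendix A. Convergence of best approximations

The following is a weighted form of Bernstein's classical passage from polynomial to band-limited approximation.

Consider functions $B_\epsilon,M_\epsilon$, either on $\mathbb R$ or periodic with period tending to infinity, and a bandwidth $r_\epsilon\to r>0$. In the periodic case, integrals and bounds refer to the period centered at $0$. Assume that $B_\epsilon\to B$ and $M_\epsilon\to M$ pointwise off $0$, and that uniformly
$$M_\epsilon\asymp(m_\epsilon+|k|)^{-1/3},\qquad|B_\epsilon|\le C(1+|k|)^2,\qquad|B_\epsilon'''|\le C|k|^{-4/3}\ \text{ for }|k|\ge1,$$
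where $m_\epsilon\ge0$ converges. Then the best approximation errors tend to $E_r(B,M)<\infty$.

*Reduction.* Take a Schwartz function $\chi$ whose Fourier transform equals $1$ near $0$ and is supported in $[-r/2,r/2]$. Subtracting $\chi*B_\epsilon$ from $B_\epsilon$, and $\chi*B$ from $B$, changes neither the errors nor the pointwise convergence.

All moments of $\chi$ of positive order vanish. Apply Taylor's formula to $B_\epsilon(k-v)$ for $|v|\le|k|/2$, and use the rapid decay of $\chi(v)$ elsewhere. This shows that after the subtraction $|B_\epsilon|\le C(1+|k|)^{-4/3}$.

*Lower bound.* The minimizers $U_\epsilon$ have bounded norm for the weight $M_\epsilon$. They are therefore bounded in $L^2(\mathbb R,(1+|k|)^{-2}dk)$, also in the periodic case. Any weak limit $U$ has spectrum in $[-r,r]$. On compact sets avoiding $0$, the functions $\sqrt{M_\epsilon}(B_\epsilon-U_\epsilon)$ converge weakly to $\sqrt M(B-U)$ along the same subsequence. Lower semicontinuity of the norm bounds the lower limit of the errors by $E_r(B,M)$.

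*Upper bound.* Let $U\in L^2(M)$ have spectrum in $[-r,r]$. Replace it by $U(sk)\chi(\nu k)/\chi(0)$, where $\chi$ is chosen with $\chi(0)\neq0$, and let $\nu\to0$ and then $s\uparrow1$. Dilations near the identity are uniformly bounded and strongly continuous on $L^2(M)$. So $U$ is approximated by Schwartz functions with spectrum in $(-r,r)$.

Such a function, periodized if necessary, is admissible for small $\epsilon$. Its error converges by dominated convergence, which gives the upper bound.

## Appendix B. The scaling function at small distance

Let $M_0=|k|^{-1/3}$. Rescaling $k\to k/r$ in (4.1) and applying Appendix A gives
$$\lim_{r\to0}r^4F(r)=\tfrac12\,E_1\big(k|k|^{2/3},M_0\big).$$

The Hankel transform
$$\varphi^\sharp(\omega)=\int_0^\infty\varphi(k)\,(k\omega)^{-1/3}J_{1/3}(k\omega)\,k^{5/3}dk$$
is a unitary involution of $L^2(k^{5/3}dk)$. The even entire functions of exponential type at most $r$ in this space are those whose transform is supported in $[0,r]$ [21]. Hence, for even $\varphi$ in this space,
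$$E_r(k\varphi,M_0)=2\int_r^\infty|\varphi^\sharp(\omega)|^2\,\omega^{5/3}d\omega .$$

For $y>0$ we have the pair
$$\varphi_y(k)=|k|^{-2/3}\,{\rm Im}\exp\big(-ye^{-\mathrm i\pi/3}|k|^{2/3}\big),\qquad\varphi_y^\sharp(\omega)=\frac{2y^2}{3\sqrt3}\,\omega^{-10/3}\exp\Big(-\frac{4y^3}{27\omega^2}\Big).$$
To verify it, transform the second function and integrate against $y^{s-1}dy$ with $0<s<1/4$. Weber's integral for $\int\omega^\mu J_{1/3}(k\omega)\,d\omega$ and the triplication formula for $\Gamma$ give $\Gamma(s)\sin(\pi s/3)\,k^{-2(s+1)/3}$. This is also the Mellin transform of $\varphi_y(k)$.

As $y\to0$, the function $\frac{4k}{\sqrt3y^2}\big(\frac{\sqrt3}2y-\varphi_y\big)$ tends to $k|k|^{2/3}$ and satisfies the bounds of Appendix A. Its linear term is band-limited and does not affect the error. Therefore
$$E_1\big(k|k|^{2/3},M_0\big)=2\Big(\frac89\Big)^2\int_1^\infty\frac{d\omega}{\omega^5}=\frac{32}{81},$$
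which proves the first estimate in (4.3).
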